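\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eproof}{\hfill$\diamondsuit$\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\div}{{\rm div}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sm}{{\mathsf m}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\vt}{\vartheta}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Two-point Carleman estimates and the Calder\'on problem for unbounded magnetic and Yang--Mills potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the inverse boundary problem for a Schr\"odinger operator with a matrix-valued vector potential in dimension $n\ge3$. We prove that the Cauchy data determine, up to gauge, a vector potential in $L^p$, $p>2n$, together with an electric potential in $L^q$, $q>2n/3$. No smallness, symmetry or differentiability is assumed. This settles the uniqueness problem for bounded measurable Yang--Mills potentials. It also gives uniqueness for large unbounded magnetic potentials in the scalar case.
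\end{abstract}

\section{Introduction}\label{sec1}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded open set with Lipschitz boundary. Let $A=(A^1,\dots,A^n)$ and $V$ be functions whose components are complex $N\times N$ matrices, with
\begin{equation}\label{1.1}
A\in L^p(\Omega),\quad p>2n,\qquad V\in L^q(\Omega),\quad q>2n/3.
\end{equation}
The Schr\"odinger equation with Yang--Mills potential $A$ is
\begin{equation}\label{1.2}
(\nabla+A)\cdot(\nabla+A)u+Vu=0\quad\text{in }\Omega,
\end{equation}
where $u$ takes values in $\C^N$. For $N=1$ and purely imaginary $A$, this is the magnetic Schr\"odinger equation. The Cauchy data set ${\mathcal C}(A,V)$ consists of the pairs $(u|_{\partial\Omega},\partial_\nu^Au)$, where $u\in H^1(\Omega)$ solves \eqref{1.2} and
$$
\langle\partial_\nu^Au,v\rangle=\int_\Omega\big((\nabla u+Au)\cdot(\nabla v-A^tv)-Vu\cdot v\big)\,dx,\qquad v\in H^1(\Omega).
$$
Suppose that $G\in W^{1,p}(\Omega)$ is invertible on $\overline\Omega$ and equals $I$ on $\partial\Omega$. Then the gauge transformation
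\begin{equation}\label{1.3}
A_2=GA_1G^{-1}-(\nabla G)G^{-1},\qquad V_2=GV_1G^{-1}
\end{equation}
preserves the Cauchy data. The Calder\'on problem asks whether this is the only obstruction to uniqueness.

For $N=1$, the answer is yes by the work of Sylvester and Uhlmann for $A=0$ \cite{su}, Sun for small magnetic fields \cite{sun}, Nakamura, Sun and Uhlmann for smooth coefficients \cite{nsu}, Salo for Dini continuous $A$ \cite{sa}, and Krupchyk and Uhlmann for $A,V\in L^\infty$ \cite{ku}. Haberman \cite{ha} treated unbounded $A$ on a ball in $\R^3$, assuming that $A$ is small in $W^{s,3}$ for some $s>0$. The conductivity equation corresponds to a first order coefficient that is a gradient. For it, uniqueness is known for Lipschitz conductivities \cite{cr} and has recently been obtained in $W^{1,n}$ \cite{cjlt}. For $N\ge2$, uniqueness was proved by Eskin \cite{es} and extended by Ceki\'c \cite{ce}. Both work with smooth potentials, and differentiate the solution of a matrix transport equation with respect to its direction. As far as we know, the problem has remained open for bounded measurable $A$ when $N\ge2$, and for large $A\in L^p$, for every finite $p$, even when $N=1$. We solve it under the assumption \eqref{1.1}.

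Our starting point is the method by which Lin, Nakamura and Wang \cite{lnw} bounded the vanishing order for the Lam\'e system with Lipschitz coefficients. They pass to a system with constant principal coefficients and leave the term that cannot be differentiated under a divergence. They then apply a Carleman estimate with a singular weight that accepts this divergence as a source, a device going back to \cite{fl}. We use the same scheme to bound the order of a pole.

Specifically, both equations to be compared can be written as
\begin{equation}\label{1.4}
Pu=\Delta u+\div(\sB u)+\sA\cdot\nabla u=0,\qquad \sA,\sB\in L^p(\R^n).
\end{equation}
From equality of the Cauchy data we construct a kernel $H(x,y)$, $x\ne y$, which solves one equation in $x$ and the transpose of the other in $y$. Put $x=c+z$ and $y=c-z$, so that $\nabla_c=\nabla_x+\nabla_y$. Since $\sA(x)$ does not depend on $y$, the equation in $x$ becomes
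\begin{equation}\label{1.5}
\Delta_xH=-\div_x(\sB(x)H)+\div_y(\sA(x)H)-\sA(x)\cdot\nabla_cH .
\end{equation}
The equation in $y$ has the same form with $x$ and $y$ exchanged. Adding and subtracting the two gives
\begin{equation}\label{1.6}
\begin{cases}
(\Delta_c+\Delta_z)H=\div\,g_1+f_1,\\
\nabla_c\cdot\nabla_zH=\div\,g_2+f_2,
\end{cases}
\qquad |g_j|\le\sm|H|,\quad |f_j|\le\sm|\nabla_cH|.
\end{equation}
Here the divergence is taken in $(c,z)$, and $\sup_z\|\sm(\cdot,z)\|_{L^p}<\infty$. At first we know only that $H$ grows at most like $\exp(C|x-y|^{-\sigma})$. A Carleman estimate for \eqref{1.6}, followed by a blow-up argument, shows that $H$ is less singular than a dipole. Such a kernel acts on solutions as multiplication by a matrix, and that matrix is the gauge. No complex geometrical optics solutions are used.

Several other ingredients have antecedents. Lemma~\ref{lem2.1} is a version of the convexified estimate of \cite{st}, in which the convexity grows with the parameter. A divergence is removed by an elliptic correction in \cite{klw}, as it is in Lemma~\ref{lem2.4}. Carrying solutions from one medium to the other, with bounds from a Carleman estimate, appears for smooth elasticity in \cite{oa1}. Continuation of Green's functions was used in the analytic category in \cite{ltu}. The series in Lemma~\ref{lem3.1} imitates P\'olya's theorem on the Borel transform \cite{bo}. The equation for the leading singularity in Lemma~\ref{lem3.3} is of conformal Killing type; compare \cite{ea}. Finally, a solution of the smooth anisotropic Calder\'on problem has been announced in \cite{oa2}. We use no result from it, and claim no priority for the idea of a kernel attached to two media.

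The main results are as follows.

\begin{theorem}\label{thm1.1}
Let $(A_1,V_1)$ and $(A_2,V_2)$ satisfy \eqref{1.1}. If ${\mathcal C}(A_1,V_1)={\mathcal C}(A_2,V_2)$, then there is $G\in W^{1,p}(\Omega)$, invertible on $\overline\Omega$ and equal to $I$ on $\partial\Omega$, such that \eqref{1.3} holds. In particular, if $N=1$, then $dA_1=dA_2$ and $V_1=V_2$ in $\Omega$.
\end{theorem}

\begin{remark}\label{rem1.2}
The scale invariant exponent for $A$ is $p=n$. Our proof does not reach the range $n\le p\le2n$, because the absorption arguments in Lemmas~\ref{lem2.1} and \ref{lem2.5} require $p>2n$. Thus Theorem~\ref{thm1.1} contains the uniqueness results of {\rm\cite{ku,es}} on Lipschitz domains, but not those of {\rm\cite{ha,cjlt}}.
\end{remark}

For the convection system $\Delta u+A\cdot\nabla u=0$, the Cauchy data are defined in the same way from the form $\int_\Omega(\nabla u\cdot\nabla v-(A\cdot\nabla u)\cdot v)\,dx$. In this case there is no gauge freedom.

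\begin{theorem}\label{thm1.3}
Let $A_1,A_2\in L^p(\Omega)$, $p>2n$, be scalar or matrix-valued. If the systems $\Delta u+A_j\cdot\nabla u=0$ have the same Cauchy data, then $A_1=A_2$.
\end{theorem}

\section{Carleman estimates}\label{sec2}

We fix
$$
\vt=\frac np<\frac12,\qquad 2\vt<\rho<1,\qquad \sigma=\frac{\rho}{1-\rho},\qquad\alpha=\sigma+1.
$$
Let $\cP$ be the class of operators \eqref{1.4}, with matrices of any size. We write $B_r$ for the ball of radius $r$ about $0$, and $\|\cdot\|$ for the $L^2$ norm. Constants implicit in $\lesssim$ may depend on $n,p,\rho$ and the operators, but not on the parameters $\tau,k,r,\ell$ used below.

The class $\cP$ is closed under transposition. It is also closed under addition of a compactly supported potential $V\in L^{np/(n+p)}$. Indeed, $V=\div\,W$, where $W\in L^p$ is the gradient of the Newtonian potential of $V$, and $Vu=\div(Wu)-W\cdot\nabla u$.

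On $\R^n$, or on a fixed ball, the H\"older and Sobolev inequalities give
\begin{equation}\label{2.1}
\|\sm v\|\lesssim\|\sm\|_{L^p}\|v\|^{1-\vt}\|v\|_{H^1}^{\vt}.
\end{equation}
We also use the standard interior estimate for $H^1$ solutions of $Pu=0$ in $B(x,2s)$, $s\le1$:
\begin{equation}\label{2.2}
\sup_{B(x,s)}|u|+s^{1-\vt}\|\nabla u\|_{L^p(B(x,s))}\lesssim s^{-n/2}\|u\|_{L^2(B(x,2s))}.
\end{equation}
It follows from Caccioppoli's inequality and finitely many applications of the $W^{1,t}$ estimates for the Laplacian, since $p>n$.

Our first estimate has a linear weight and a subexponential constant.

\begin{lemma}\label{lem2.1}
Let $P\in\cP$. There is $C$ such that for all $\tau\ge0$, all unit vectors $e$, and all $w\in H^1(\R^n)$ supported in $\overline B_5$,
\begin{equation}\label{2.3}
\|e^{\tau e\cdot x}w\|_{H^1}\le Ce^{C\tau^\rho}\|e^{\tau e\cdot x}Pw\|_{H^{-1}}.
\end{equation}
\end{lemma}

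\pf It suffices to treat large $\tau$ and $w\in C_0^\infty(B_6)$. Put $t=e\cdot x$, $M=\tau^\rho$ and $\phi=\tau t+Mt^2/2$. Then $\tau/2\le\phi'\le2\tau$ for $|t|\le7$. Write $\|v\|_s=\|(\tau^2-\Delta)^{s/2}v\|$, $W=e^\phi w$ and $F=e^\phi\Delta w$. We can decompose $F=F_0+\div F_1$, with $F_0,F_1$ supported in $|t|\le7$ and
$$
\tau^{-1}\|F_0\|+\|F_1\|\lesssim\|F\|_{-1}.
$$
Take the Fourier transform in the variables orthogonal to $e$, with dual variable $\xi$, and let $L^\pm=\partial_t-\phi'\pm|\xi|$. Then $\hat F=L^-Y$ with $Y=L^+\hat W$, and therefore
$$
L^-(Y-e\cdot\hat F_1)=\hat F_0+(\phi'+|\xi|)\,e\cdot\hat F_1+i\xi\cdot\hat F_1 .
$$
Pairing $L^-v$ with $\bar v$ gives $\|L^-v\|_{L^2_t}\ge(\tau/2+|\xi|)\|v\|_{L^2_t}$ for $v$ supported in $|t|\le7$. Hence $\|Y\|\lesssim\|F\|_{-1}$. Integration by parts also gives
$$
\|Y\|^2=\|\partial_t\hat W\|^2+\|(|\xi|-\phi')\hat W\|^2+M\|\hat W\|^2.
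$$
Consequently,
\begin{equation}\label{2.4}
\sqrt M\,\|W\|_1\lesssim\tau\|e^\phi\Delta w\|_{-1}.
\end{equation}
By \eqref{2.1}, multiplication by $\sA$ or $\sB$ has norm $\lesssim\tau^{\vt-1}$ from $\|\cdot\|_1$ to $L^2$. By duality the same holds from $L^2$ to $\|\cdot\|_{-1}$. Thus
$$
\tau\|e^\phi(P-\Delta)w\|_{-1}\lesssim\tau^{\vt}\|W\|_1 .
$$
Since $\rho>2\vt$, we may replace $\Delta$ by $P$ in \eqref{2.4}. Removing the factor $e^{Mt^2/2}$ and returning to the usual Sobolev norms costs at most $Ce^{C\tau^\rho}$.\eproof

\begin{lemma}\label{lem2.2}
Let $P\in\cP$. A solution of $Pu=0$ in a connected open set that vanishes on a nonempty open subset vanishes identically.
\end{lemma}

\pf It is enough to show that if $u$ vanishes in a ball, then it vanishes near any point $x_1$ of the bounding sphere that lies in its domain. Let $u^*$ be the Kelvin transform of $u$ in this sphere. Near $x_1$, it vanishes outside the ball and solves $P^*u^*=0$ for some $P^*\in\cP$. Here the additional zeroth order term lies in $L^p$ and is rewritten as above.

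Translate $x_1$ to $0$, and let $e$ be the outer normal there. Take $\chi$ equal to $1$ on $[-2\delta,\infty)$ and to $0$ on $(-\infty,-3\delta]$. For small $\delta$, the function $w=\chi(e\cdot x)u^*$ has compact support near $0$, and $P^*w$ is supported in $e\cdot x\le-2\delta$. Letting $\tau\to\infty$ in \eqref{2.3} gives $w=0$ for $e\cdot x>-\delta$.\eproof

We now pass to the variables $(c,z)\in\R^{2n}$ and write $\Box=\nabla_c\cdot\nabla_z$. For $0<r\le1$ and $k\ge1$, set
$$
Q=B_3\times\{r/4<|z|<4r\},\qquad Q'=B_2\times\{r/2<|z|<2r\},
$$
\begin{equation}\label{2.5}
\varphi=\frac M2|c|^2+\psi(|z|),\qquad M=k^\rho,\qquad\psi(t)=\frac{k}{2\alpha}\Big(1-\Big(\frac rt\Big)^{2\alpha}\Big).
\end{equation}
For $E\subset Q$, let
$$
\tn{F}_E=\sqrt M\,\|e^\varphi F\|_{L^2(E)}+k^{-1/2}\|e^\varphi\nabla_cF\|_{L^2(E)}.
$$
The function $\psi$ is concave in $\log t$, which is the wrong sign for a Carleman estimate for $\Delta_z$. The operator $\Box$ tolerates this sign, and that is what will limit the growth of $H$.

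\begin{lemma}\label{lem2.3}
For all sufficiently large $k$, all $r\le1$ and all $F\in C_0^\infty(Q)$,
\begin{equation}\label{2.6}
\tn{F}_Q\lesssim\frac rk\,\|e^\varphi\Box F\|.
\end{equation}
\end{lemma}

\pf Put
$$
W=e^\varphi F,\qquad X_j=\partial_{c_j}-Mc_j,\qquad Z_j=\partial_{z_j}-\partial_{z_j}\psi,\qquad T=\sum_jX_jZ_j .
$$
Then $TW=e^\varphi\Box F$. The $X_j$ and their adjoints commute with the $Z_l$ and their adjoints. Moreover, $[X_j^*,X_l]=2M\delta_{jl}$ and $[Z_j^*,Z_l]=2\partial_j\partial_l\psi$. It follows that
$$
T^*T-TT^*=2M\sum_jZ_j^*Z_j+2\sum_{j,l}(\partial_j\partial_l\psi)X_lX_j^* .
$$
With $\omega=z/|z|$, the Hessian of $\psi(|z|)$ is $|z|^{-1}\psi'\,(I-(2\alpha+2)\omega\otimes\omega)$. Therefore
\begin{equation}\label{2.7}
\begin{split}
\|TW\|^2={}&\|T^*W\|^2+2M\|ZW\|^2\\
&+2\iint\frac{\psi'}{|z|}\Big(|X^*W|^2-(2\alpha+2)|\omega\cdot X^*W|^2\Big)\,dc\,dz .
\end{split}
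\end{equation}
The relations $X^*=-X-2Mc$ and $Z^*=-Z-2\psi'\omega$ give
$$
2\psi'\,\omega\cdot X^*W=TW-T^*W+2Mc\cdot ZW.
$$
On $Q$, the quantity $|z|\psi'$ is comparable to $k$. Hence the negative term in \eqref{2.7} has size at most
$$
Ck^{-1}\big(\|TW\|^2+\|T^*W\|^2+M^2\|ZW\|^2\big).
$$
Since $M/k\to0$, for large $k$ we obtain
\begin{equation}\label{2.8}
M\|ZW\|^2+kr^{-2}\|X^*W\|^2\lesssim\|TW\|^2.
\end{equation}
Next,
$$
{\rm Re}\iint(z\cdot ZW)\overline W=-\iint\Big(\frac n2+|z|\psi'\Big)|W|^2,
$$
so $k\|W\|\lesssim r\|ZW\|$. Finally, $XW=e^\varphi\nabla_cF$ and $\|XW\|^2=\|X^*W\|^2+2nM\|W\|^2$. Inserting these facts in \eqref{2.8} proves \eqref{2.6}.\eproof

We call $H\in H^1_{loc}$ a \emph{bi-solution} if it solves an equation of class $\cP$ in $x$ and another such equation in $y$. We have $\Delta_x+\Delta_y=\frac12(\Delta_c+\Delta_z)$ and $\Delta_x-\Delta_y=\Box$. Thus, by \eqref{1.5}, every bi-solution satisfies \eqref{1.6}.

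The operator $\Box$ is not elliptic, so the first equation in \eqref{1.6} is needed to accommodate the divergence. Let $\eta\in C_0^\infty(\R^{2n})$ be radial, supported in the unit ball, and of integral $1$. Let $S$ be convolution with $\eta_\ell=\ell^{-2n}\eta(\cdot/\ell)$. We write
$$
\|v\|_{*,E}^2=\int_E(|v|^2+|\nabla_cv|^2)\,dc\,dz.
$$

\begin{lemma}\label{lem2.4}
Let $Q_2$ be the product of $B_3$ and a spherical shell in $z$. Let $Q_1\subset Q_2$ have distance greater than $\ell$ from $\partial Q_2$. Suppose that a real function $\phi$ differs by at most $C_0$ at any two points of $Q_2$ within distance $4n\ell$. If $H\in H^1(Q_2)$ is a bi-solution, then, with a constant depending also on $C_0$,
\begin{equation}\label{2.9}
\begin{split}
&\ell\|e^\phi\Box SH\|_{L^2(Q_1)}+\ell^{-1}\|e^\phi(H-SH)\|_{L^2(Q_1)}+\|e^\phi\nabla(H-SH)\|_{L^2(Q_1)}\\
&\qquad\lesssim\|e^\phi H\|_{L^2(Q_2)}^{1-\vt}\|e^\phi H\|_{*,Q_2}^{\vt}+\ell^{1-\vt}\|e^\phi\nabla_cH\|_{L^2(Q_2)}.
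\end{split}
\end{equation}
\end{lemma}

\pf Let $\Gamma_{2n}$ be the fundamental solution of the Laplacian in $\R^{2n}$, and put $K=\Gamma_{2n}-\Gamma_{2n}*\eta_\ell$. By the mean value property, $K$ is supported in the closed ball of radius $\ell$. Also $|\nabla^jK|\lesssim|(c,z)|^{2-2n-j}$ for $j=0,1$. By \eqref{1.6}, on $Q_1$ we have
$$
H-SH=K*(\div\,g_1+f_1),\qquad\Box SH=\eta_\ell*(\div\,g_2+f_2).
$$
Convolution with $\nabla\eta_\ell$, $\nabla K$ and $\nabla^2K$ has $L^2$ operator norm $\lesssim\ell^{-1}$, $\ell$ and $1$, respectively. The last bound follows from Plancherel's theorem. These bounds persist with the weight $e^\phi$, as one sees by splitting $g_j$ into cubes of side $\ell$.

Let $1/s=1/2+1/p$. The norms of $\eta_\ell$, $K$ and $\nabla K$ in $L^1_zL^{p'}_c$ are $\lesssim\ell^{-\vt}$, $\ell^{2-\vt}$ and $\ell^{1-\vt}$, respectively. By Young's inequality, the left side of \eqref{2.9} is therefore
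$$
\lesssim\sum_{j=1}^2\Big(\|e^\phi g_j\|_{L^2(Q_2)}+\ell^{1-\vt}\|e^\phi f_j\|_{L^2_zL^s_c(Q_2)}\Big).
$$
For each $z$, estimate $g_j$ by \eqref{2.1} on $B_3$, and $f_j$ by H\"older's inequality. Integration in $z$ gives \eqref{2.9}.\eproof

The two lemmas combine into the estimate that we shall apply to the kernel.

\begin{lemma}\label{lem2.5}
For all sufficiently large $k$, all $r\le1$ and every bi-solution $H\in H^1(Q)$,
\begin{equation}\label{2.10}
\tn{H}_{Q'}\lesssim\tn{H}_{Q\setminus Q'}.
\end{equation}
\end{lemma}

\pf Take $\ell=r/k$, so that $|\nabla\varphi|\lesssim\ell^{-1}$ near $Q$. Choose cut-off functions $\chi(c)$ and $\zeta(z/r)$ whose product is supported in $Q$ and equals $1$ near $\overline{Q'}$. Apply Lemma~\ref{lem2.3} to $\chi\zeta SH$. The commutator is
$$
[\Box,\chi\zeta]SH=\chi\nabla_z\zeta\cdot S\nabla_cH+\zeta\nabla\chi\cdot\nabla_zSH+(\nabla\chi\cdot\nabla_z\zeta)SH.
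$$
For large $k$ it involves only the values of $H$ in $Q\setminus Q'$. Since $|\nabla_z\zeta|\lesssim r^{-1}$ and $\nabla S$ has norm $\lesssim\ell^{-1}$,
$$
\ell\|e^\varphi[\Box,\chi\zeta]SH\|\lesssim\tn{H}_{Q\setminus Q'}.
$$
We estimate $\Box SH$ and $H-SH$ by Lemma~\ref{lem2.4}, noting that $\ell\sqrt M\le1$. We also have
$$
\|e^\varphi H\|_{L^2(Q)}\le M^{-1/2}\tn{H}_Q,\qquad
\|e^\varphi H\|_{*,Q}+\|e^\varphi\nabla_cH\|_{L^2(Q)}\lesssim k^{1/2}\tn{H}_Q.
$$
Together these give
$$
\tn{H}_{Q'}\lesssim\tn{H}_{Q\setminus Q'}+\big(k^{(\vt-\rho(1-\vt))/2}+k^{\vt-1/2}\big)\tn{H}_Q.
$$
Both exponents are negative, because $\vt<1/2$ and $\rho>2\vt$. The last term can thus be absorbed for large $k$.\eproof

\section{Proof of Theorem \ref{thm1.1} and Theorem \ref{thm1.3}}\label{sec3}

The two theorems are proved together. By scaling, assume that $\overline\Omega\subset B_1$, and put $D=B_5$. Extend the coefficients by zero. In Theorem~\ref{thm1.1}, decrease $p$ if necessary so that $q\ge np/(n+p)$. We obtain operators $P_1,P_2\in\cP$, both equal to $\Delta$ outside $\overline\Omega$. Their coefficients satisfy $\sA_j+\sB_j=2A_j$ in Theorem~\ref{thm1.1}, and $\sA_j+\sB_j=A_j$ in Theorem~\ref{thm1.3}.

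Let $v\in H^1(D)$ solve $P_1v=0$ in $D$. Replace it in $\Omega$ by a solution of the second equation with the same Cauchy data, and call the result ${\mathcal T}v$. Then $P_2{\mathcal T}v=0$ in $D$. The difference $w={\mathcal T}v-v$ is supported in $\overline\Omega$ and satisfies $P_2w=(P_1-P_2)v$. By Lemma~\ref{lem2.1}, $w$ is uniquely determined and
\begin{equation}\label{3.1}
\|e^{\tau e\cdot x}{\mathcal T}v\|_{H^1(D)}\lesssim e^{C\tau^\rho}\|e^{\tau e\cdot x}v\|_{H^1(D)}.
\end{equation}

Let ${\mathcal F}$ be the space of $f\in H^{-1}(\R^n)$ supported in $\overline D$. Apply Lemma~\ref{lem2.1} to $P_1^t$ with the direction $-e$, and use the Hahn--Banach theorem. For each $f\in{\mathcal F}$, this gives a solution of $P_1w=f$ in $D$ with
\begin{equation}\label{3.2}
\|e^{\tau e\cdot x}w\|_{H^1(D)}\lesssim e^{C\tau^\rho}\|e^{\tau e\cdot x}f\|_{H^{-1}}.
\end{equation}
There is also a bounded linear map $R:{\mathcal F}\to H^1(D)$ such that
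\begin{equation}\label{3.3}
P_1Rf=f\ \text{ in }D,\qquad RP_1w=w\ \text{ for }w\in H^1_0(D),
\end{equation}
where $w$ is extended by zero. Indeed, by \eqref{2.3}, $P_1$ maps $H_0^1(D)$ isomorphically onto a closed subspace of ${\mathcal F}$. Let $R$ be the inverse on this subspace. On its orthogonal complement, let $Rf$ be the solution of least norm.

\begin{lemma}\label{lem3.1}
There is a continuous matrix function $H(x,y)$, defined for distinct $x,y\in B_4$, with the following properties.
\begin{itemize}
\item[\rm(i)] Its columns solve $P_2u=0$ in $x$, and its rows solve $P_1^tv=0$ in $y$.
\item[\rm(ii)] For $x\notin\overline\Omega$, it coincides with the Schwartz kernel of $R$ off the diagonal.
\item[\rm(iii)] $|H(x,y)|\lesssim\exp(C|x-y|^{-\sigma})$.
\end{itemize}
\end{lemma}

\pf Let $f\in{\mathcal F}$ be supported in $\{e\cdot x\le t\}$, where $|t|\le5$. Put $\Pi=\{e\cdot x>t\}$ and $E_m=e^{m(e\cdot x-t)}$. Multiplying $E_m$ by a cut-off that vanishes for $e\cdot x>t+1/(m+1)$, we see that $\|E_mf\|_{H^{-1}}\lesssim(1+m)\|f\|_{H^{-1}}$.

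Let $w_0=Rf$, and for $m\ge1$ let $w_m$ be given by \eqref{3.2} with $\tau=m$. Then $v_m=w_m-w_{m+1}$ solves $P_1v_m=0$ in $D$. By \eqref{3.1} and \eqref{3.2},
$$
\|E_mw_m\|_{H^1(D)}+\|E_m{\mathcal T}v_m\|_{H^1(D)}\lesssim e^{Cm^\rho}\|f\|_{H^{-1}}.
$$
Since $\rho<1$, the series $\sum v_m$ converges to $Rf$ locally in $D\cap\Pi$. For the same reason,
$$
{\mathcal H}f=\sum_{m\ge0}{\mathcal T}v_m
$$
converges there. Its sum solves $P_2{\mathcal H}f=0$ and equals $Rf$ outside $\overline\Omega$. For $0<\delta\le10$,
\begin{equation}\label{3.4}
\begin{split}
\|{\mathcal H}f\|_{H^1(D\cap\{e\cdot x>t+\delta\})}&\lesssim\sum_{m\ge0}e^{Cm^\rho-m\delta}\|f\|_{H^{-1}}\\
&\lesssim\exp(C'\delta^{-\sigma})\|f\|_{H^{-1}}.
\end{split}
\end{equation}

Suppose that $\Pi'$ is another such half-space. If the convex set $D\cap\Pi\cap\Pi'$ is nonempty, it contains a chord of $D$, so it meets the exterior of $\overline\Omega$. By Lemma~\ref{lem2.2}, the two constructions agree on it. Thus ${\mathcal H}f$ is well defined in $D$ outside the convex hull of the support of $f$, and it depends linearly on $f$. The same uniqueness argument and \eqref{3.3} show that ${\mathcal H}P_1w=0$ outside any ball that contains the support of $w\in H_0^1(D)$.

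Now take distinct $x_0,y_0\in B_4$, and put $d=|x_0-y_0|$. Let $O$ and $O'$ be the balls of radius $d/100$ about $x_0$ and $y_0$. By \eqref{3.4} and \eqref{2.2}, for $x\in O$ the map $f\mapsto{\mathcal H}f(x)$ is bounded on the $H^{-1}$ distributions supported in $\overline{O'}$. Its norm is $\lesssim\exp(Cd^{-\sigma})$, and it depends continuously on $x$ in norm. It is therefore represented by a matrix $H(x,\cdot)\in H^1(O')$.

The rows of this matrix solve the transposed equation, because ${\mathcal H}P_1w=0$. Another application of \eqref{2.2} gives joint continuity and (iii). Letting $f$ run through an approximate identity shows that the columns solve $P_2u=0$. These local kernels agree on overlaps, and (ii) holds by construction.\eproof

Regard $H$ as a vector with $N^2$ components. By \eqref{2.2}, it is a bi-solution. For $0<s<t\le1/4$, write
$$
\|H\|_{s,t}=\|H\|_{*,B_3\times\{s<|z|<t\}},\qquad J(r)=\|H\|_{r,1/4}.
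$$
Then $J(r)\lesssim\exp(Cr^{-\sigma})$.

Let $\Gamma$ be the fundamental solution of the Laplacian in $\R^n$. By \eqref{3.3}, the kernel of $R$ minus $\Gamma(x-y)I$ is harmonic in each variable on $(D\setminus\overline\Omega)^2$. It is therefore smooth there. Hence
\begin{equation}\label{3.5}
|H|+|\nabla_cH|\lesssim|z|^{2-n}\qquad\text{for }3/2\le|c|\le3,\quad|z|\le1/4 .
\end{equation}

\begin{lemma}\label{lem3.2}
There is $k_0$ such that $J(r)\lesssim r^{-k_0}$ for $0<r<1/4$.
\end{lemma}

\pf Let $k_0\ge n$ be large, and for $0<\varepsilon<1$ put $\theta(t)=t^{k_0}\exp(-\varepsilon t^{-\alpha})$. Since $\alpha>\sigma$, the function $\theta J$ attains its maximum at some $r>0$. It suffices to bound $\theta(r)J(r)$ independently of $\varepsilon$. This is clear if $r\ge1/16$, so assume that $r<1/16$.

Take $k=k_0+\alpha\varepsilon r^{-\alpha}$ in \eqref{2.5}. By maximality and the inequality $\log s\ge(1-s^{-\alpha})/\alpha$,
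$$
J(sr)\le J(r)\exp\Big(-\frac k\alpha(1-s^{-\alpha})\Big),\qquad 1/4\le s\le4.
$$
Consequently,
\begin{equation}\label{3.6}
e^{\psi(sr)}J(sr)\le J(r)\exp\Big(-\frac{k}{2\alpha}(1-s^{-\alpha})^2\Big).
\end{equation}
For $s\le1/2$ or $s\ge2$, the right side is at most $e^{-\kappa k}J(r)$, where $\kappa>0$ depends only on $\alpha$.

Divide the two shells $r/4<|z|<r/2$ and $2r<|z|<4r$ into $O(k)$ shells of width at most $r/k$. On each of these, $\psi$ varies by a bounded amount, and we apply \eqref{3.6}. On the rest of $Q\setminus Q'$ we use \eqref{3.5} and $\psi\le k/(2\alpha)$. This gives
$$
\tn{H}_{Q\setminus Q'}\lesssim ke^{5M}\big(e^{-\kappa k}J(r)+e^{k/(2\alpha)}r^{2-n/2}\big).
$$
On the other hand, $\varphi\ge0$ when $|z|\ge r$, so
$$
J(r)\le J(2r)+\|H\|_{r,2r}\lesssim e^{-\kappa k}J(r)+k^{1/2}\tn{H}_{Q'}+r^{2-n/2}.
$$
Lemma~\ref{lem2.5} now yields
$$
J(r)\lesssim k^2e^{5k^\rho}\big(e^{-\kappa k}J(r)+e^{k/(2\alpha)}r^{2-n/2}\big).
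$$
If $k_0$ is large enough, the first term is absorbed and $J(r)\lesssim e^{k/\alpha}r^{2-n/2}$. Since $\theta(r)=r^{k_0}e^{-(k-k_0)/\alpha}$, we conclude that $\theta(r)J(r)\lesssim e^{k_0/\alpha}$. Letting $\varepsilon\to0$ finishes the proof.\eproof

The next lemma says that, on average, $|H|\lesssim|x-y|^{3/2-n}$. This lies between the singularities of a monopole and a dipole.

\begin{lemma}\label{lem3.3}
For $r=2^{-j}$, $j\ge3$, we have $\|H\|_{r,2r}\lesssim r^{(3-n)/2}$.
\end{lemma}

\pf Put $\nu_j=r^{(n-3)/2}\|H\|_{r,2r}$ with $r=2^{-j}$, and suppose that $\nu_j$ is unbounded. Let $m=k_0+1$. By Lemma~\ref{lem3.2}, for each $i$ there is an index $j(i)$ that maximizes
$$
\nu_j/\max\{1,2^{m(j-i)}\}.
$$
The maximum is at least $\max_{j\le i}\nu_j$. Hence $\nu_{j(i)}\to\infty$ and $\varepsilon_i=2^{-j(i)}\to0$. Define
$$
h_i(c,z)=\varepsilon_i^{\,n-3/2}H(c,\varepsilon_iz)/\nu_{j(i)}.
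$$
For every integer power $t$ of $2$, and all large $i$,
\begin{equation}\label{3.7}
\|h_i\|_{1,2}=1,\qquad\|h_i\|_{t,2t}\le t^{(3-n)/2}\max\{1,t^{-m}\}.
\end{equation}
By \eqref{3.5}, $h_i$ and $\nabla_ch_i$ tend to zero for $3/2\le|c|\le3$, locally uniformly in $z\ne0$. After passing to a subsequence, $h_i$ converges weakly on every shell to a function $h$. It satisfies the upper bounds in \eqref{3.7} and vanishes for $|c|>3/2$.

We first show that $h=0$. Multiply the two equations \eqref{1.6} by $\varepsilon_i^2$ and $\varepsilon_i$, respectively, and rescale. The terms $g_j$ have the explicit form given by \eqref{1.5}. Since translations are continuous in $L^p$, we can pass to the limit and obtain
\begin{equation}\label{3.8}
\Delta_zh=0,\qquad\nabla_c\cdot\nabla_zh=b(c)\cdot\nabla_zh\qquad(z\ne0),
\end{equation}
with a matrix coefficient $b\in L^p$.

Expand $h$ in spherical harmonics in $z$. The bound \eqref{3.7} at infinity excludes the harmonic polynomials, and the bound at zero leaves only finitely many singular terms. Thus $h$ is a finite sum of functions $h^l$, where the components of $h^l(c,\cdot)$ lie in
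$$
{\mathcal V}_l=\{|z|^{2-n-2l}Y(z):\ Y\text{ a homogeneous harmonic polynomial of degree }l\}.
$$
Each $h^l$ is a compactly supported $H^1$ function of $c$ with values in a finite-dimensional space. By homogeneity, each $h^l$ satisfies \eqref{3.8}.

Let $v=|z|^{2-n-2l}Y\in{\mathcal V}_l$ and $\omega\in\C^n\setminus\{0\}$. If $\omega\cdot\nabla v=0$, then
$$
|z|^2\,\omega\cdot\nabla Y=(n-2+2l)(\omega\cdot z)Y.
$$
Since $n\ge3$, the polynomial $z_1^2+\dots+z_n^2$ is irreducible over $\C$, so it divides $Y$. As $Y$ is harmonic, this forces $Y=0$. By compactness, $|\omega||v|\le C_l|\omega\cdot\nabla v|$ for all $\omega\in\C^n$ and $v\in{\mathcal V}_l$, in fixed norms on these finite-dimensional spaces.

Apply this inequality with $\omega=i\xi-\tau e_1$ to the Fourier transform in $c$ of $W=e^{\tau c_1}h^l$. By \eqref{3.8} and \eqref{2.1},
$$
\tau\|W\|+\|\nabla W\|\le C_l\big\||b|\,W\big\|\le C_l'\tau^{\vt-1}\big(\tau\|W\|+\|\nabla W\|\big).
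$$
For large $\tau$ this gives $W=0$. Hence $h=0$.

To contradict \eqref{3.7}, we now prove strong convergence. Fix an integer $L\ge2$. Let $h_i^\sharp$ be obtained from $SH$ by the same rescaling, where $\ell=2^{-L-4}\varepsilon_i$. Put
$$
E_L=B_{5/2}\times\{2^{-L-1}<|z|<2^{L+1}\},\qquad E_L'=B_3\times\{2^{-L-2}<|z|<2^{L+2}\}.
$$
Lemma~\ref{lem2.4} with $\phi=0$, together with \eqref{3.7}, gives
\begin{equation}\label{3.9}
\begin{split}
&\|\Box h_i^\sharp\|_{L^2(E_L)}+\varepsilon_i^{-1}\|h_i-h_i^\sharp\|_{L^2(E_L)}+\|\nabla_c(h_i-h_i^\sharp)\|_{L^2(E_L)}\\
&\qquad\le C_L\big(\|h_i\|_{L^2(E_L')}^{1-\vt}+\varepsilon_i^{1-\vt}\big).
\end{split}
\end{equation}
In particular, $h_i-h_i^\sharp\to0$ in $L^2(E_L)$. The functions $h_i^\sharp$ are bounded in $H^1(E_L)$. Since $h=0$, Rellich's theorem gives $h_i\to0$ in $L^2(E_L)$. This holds for every $L$, so by \eqref{3.5} the right side of \eqref{3.9} tends to zero.

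It remains to control $\nabla_ch_i$. Let $w(z)=\min\{|z|^{3/4},|z|^{m+n}\}$. Consider a line $z=z_0+s\omega$, where $\omega$ is a real unit vector and $z_0\perp\omega$. Along it,
$$
\frac{d}{ds}\Big(\frac{sw^2}{|z|^2}\Big)\ge\frac{w^2}{2|z|^2}.
$$
Integration by parts gives $\|wv/|z|\|\le4\|w\,\omega\cdot\nabla v\|$ for $v\in C_0^\infty(\R^n\setminus\{0\})$. Taking the Fourier transform in $c$, we deduce
\begin{equation}\label{3.10}
\big\|w|z|^{-1}\nabla_cF\big\|\le4\|w\Box F\|,\qquad F\in C_0^\infty(\R^n\times(\R^n\setminus\{0\})).
\end{equation}

Apply \eqref{3.10} to $F=\chi(c)\zeta(z)h_i^\sharp$, supported in $E_L$. Here $\chi=1$ on $B_2$, $\zeta=1$ for $2^{-L}\le|z|\le2^L$, and $|\nabla\zeta|\lesssim|z|^{-1}$ uniformly in $L$. As $i\to\infty$, every term of $\Box F$ tends to zero in $L^2$, except possibly $\chi\nabla\zeta\cdot\nabla_ch_i^\sharp$. By \eqref{3.7} and \eqref{3.9}, the weighted norm of this term is at most $C2^{-L/4}+o(1)$, with $C$ independent of $L$. Therefore
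$$
\limsup_{i\to\infty}\|\nabla_ch_i\|_{L^2(B_2\times\{1<|z|<2\})}\le C2^{-L/4}.
$$
Since $L$ is arbitrary, $\|h_i\|_{1,2}\to0$. This contradicts \eqref{3.7}.\eproof

We can now construct the gauge. Let $P_1u=0$ in an open subset of $B_2$. At a point $x$ of this set, define
\begin{equation}\label{3.11}
\tilde u(x)=\int H(x,y)P_1(\chi u)(y)\,dy,
\end{equation}
where $\chi$ is a cut-off function supported in the set and equal to $1$ near $x$. The function
$$
P_1(\chi u)=(\Delta\chi)u+2\nabla\chi\cdot\nabla u+\nabla\chi\cdot(\sA_1+\sB_1)u
$$
vanishes near $x$. By Lemma~\ref{lem3.1}(i), $\tilde u$ does not depend on $\chi$, and $P_2\tilde u=0$. By Lemma~\ref{lem3.1}(ii) and \eqref{3.3}, $\tilde u=u$ outside $\overline\Omega$.

Suppose that $u(x)=0$. For small dyadic $r$, take $\chi=1$ on $B(x,r)$, with support in $B(x,2r)$. By Morrey's inequality, $|u|\lesssim r^{1-\vt}\|\nabla u\|_{L^p(B(x,2r))}$ on this ball. Then \eqref{3.11} gives
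\begin{equation}\label{3.12}
|\tilde u(x)|\lesssim r^{n/2-1-\vt}\|\nabla u\|_{L^p(B(x,2r))}\|H(x,\cdot)\|_{L^2(r<|x-y|<2r)}.
\end{equation}

Near each point there is an invertible matrix solution $U\in W^{1,p}$ of $P_1U=0$. To find it, rescale a ball of radius $s$ to the unit ball. The coefficients then have $L^p$ norm $O(s^{1-\vt})$. For small $s$, the Dirichlet problem with data $I$ is solved by a contraction in $W^{1,p}$, and the solution is uniformly close to $I$.

Put $G=\tilde UU^{-1}$, which belongs to $W^{1,p}_{loc}$ by \eqref{2.2}. For any local solution $u$, apply \eqref{3.12} to the solution $y\mapsto u(y)-U(y)U(x)^{-1}u(x)$. Take the $L^2$ norm in $x$ over a smaller ball and use Lemma~\ref{lem3.3}. We obtain
$$
\|\tilde u-Gu\|\le C_{u,U}\,r^{n/2-1-\vt}r^{(3-n)/2}=C_{u,U}\,r^{1/2-\vt}.
$$
Letting $r\to0$ gives $\tilde u=Gu$. In particular, $G$ is independent of the choice of $U$. It is thus defined throughout $B_2$ and equals $I$ outside $\overline\Omega$. We extend it by $I$ to $\R^n$.

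Next we show that $G$ intertwines the two operators. For $v\in W^{2,p}$,
\begin{align*}
P_1(Uv)&=U\Delta v+\big(2\nabla U+(\sA_1+\sB_1)U\big)\cdot\nabla v,\\
P_2(\tilde Uv)&=\tilde U\Delta v+\big(2\nabla\tilde U+(\sA_2+\sB_2)\tilde U\big)\cdot\nabla v.
\end{align*}
Hence
\begin{equation}\label{3.13}
P_2(GUv)-GP_1(Uv)=\big(2\nabla G+(\sA_2+\sB_2)G-G(\sA_1+\sB_1)\big)U\cdot\nabla v.
\end{equation}
The left side vanishes whenever $P_1(Uv)=0$. This condition is an equation $\Delta v+a\cdot\nabla v=0$ with $a\in L^p$. On a small ball, solve it with linear Dirichlet data by a contraction in $W^{2,p}\subset C^1$. This produces $nN$ solutions whose gradients form a basis of $\C^{N\times n}$ at each point. Therefore
\begin{equation}\label{3.14}
2\nabla G=G(\sA_1+\sB_1)-(\sA_2+\sB_2)G.
\end{equation}
Functions in $W^{1,p}$, $p>n$, are local multipliers of $H^1$ and $H^{-1}$. By \eqref{3.13} and density, it follows that
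\begin{equation}\label{3.15}
P_2(Gu)=GP_1u\qquad\text{for all }u\in H^1_{loc}.
\end{equation}

By \eqref{3.14}, $\nabla\det G=\beta\det G$ for some $\beta\in L^p$. Thus the gradient of $\log(|\det G|^2+\varepsilon)$ is bounded in $L^p$ uniformly in $\varepsilon\in(0,1)$. Since $\det G=1$ outside $\overline\Omega$, Morrey's inequality shows that $|\det G|$ is bounded below. By continuity, $G=I$ on $\partial\Omega$.

In the setting of Theorem~\ref{thm1.1}, \eqref{3.14} reads $\nabla G=GA_1-A_2G$. This is the first identity in \eqref{1.3}, and it shows that $G\in W^{1,p}$ for the original exponent $p$. It also gives $(\nabla+A_2)G=G(\nabla+A_1)$ as operators, so \eqref{3.15} reduces to $V_2G=GV_1$. When $N=1$, we have $A_1-A_2=\nabla\log G$ locally, and hence $dA_1=dA_2$. This proves Theorem~\ref{thm1.1}.

In the setting of Theorem~\ref{thm1.3}, both operators annihilate constants. So \eqref{3.15} gives $P_2(G-I)=0$. Since $G-I$ is supported in $\overline\Omega$, Lemma~\ref{lem2.1} implies that $G=I$. Then \eqref{3.14} yields $A_1=A_2$, which proves Theorem~\ref{thm1.3}.\eproof

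\begin{thebibliography}{99}
\bibitem{bo} R.P. Boas, \emph{Entire Functions}, Academic Press, New York, 1954.
\bibitem{cr} P. Caro and K.M. Rogers, \emph{Global uniqueness for the Calder\'on problem with Lipschitz conductivities}, Forum Math. Pi, \textbf{4} (2016), e2.
\bibitem{ce} M. Ceki\'c, \emph{Calder\'on problem for systems via complex parallel transport}, arXiv:2309.09348.
\bibitem{cjlt} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Determining $W^{1,n}$ conductivities for Calder\'on's problem in $\R^n$}, preprint (2026), arXiv:2610.01529.
\bibitem{ea} M. Eastwood, \emph{Higher symmetries of the Laplacian}, Ann. of Math., \textbf{161} (2005), 1645--1665.
\bibitem{es} G. Eskin, \emph{Global uniqueness in the inverse scattering problem for the Schr\"odinger operator with external Yang--Mills potentials}, Comm. Math. Phys., \textbf{222} (2001), 503--531.
\bibitem{fl} C. Fabre and G. Lebeau, \emph{Prolongement unique des solutions de l'\'equation de Stokes}, Comm. Partial Differential Equations, \textbf{21} (1996), 573--596.
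\bibitem{ha} B. Haberman, \emph{Unique determination of a magnetic Schr\"odinger operator with unbounded magnetic potential from boundary data}, Int. Math. Res. Not. (2018), 1080--1128.
\bibitem{klw} H. Koch, C.-L. Lin and J.-N. Wang, \emph{Doubling inequalities for the Lam\'e system with rough coefficients}, arXiv:1512.05613.
\bibitem{ku} K. Krupchyk and G. Uhlmann, \emph{Uniqueness in an inverse boundary problem for a magnetic Schr\"odinger operator with a bounded magnetic potential}, Comm. Math. Phys., \textbf{327} (2014), 993--1009.
\bibitem{ltu} M. Lassas, M. Taylor and G. Uhlmann, \emph{The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary}, Comm. Anal. Geom., \textbf{11} (2003), 207--221.
\bibitem{lnw} C.-L. Lin, G. Nakamura and J.-N. Wang, \emph{Optimal three-ball inequalities and quantitative uniqueness for the Lam\'e system with Lipschitz coefficients}, Duke Math. J., \textbf{155} (2010), 189--204.
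\bibitem{nsu} G. Nakamura, Z. Sun and G. Uhlmann, \emph{Global identifiability for an inverse problem for the Schr\"odinger equation in a magnetic field}, Math. Ann., \textbf{303} (1995), 377--388.
\bibitem{oa1} OpenAI, \emph{Global uniqueness for the smooth isotropic elasticity inverse problem}, preprint (2026), github.com/openai/math.
\bibitem{oa2} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint (2026), github.com/openai/math.
\bibitem{sa} M. Salo, \emph{Inverse problems for nonsmooth first order perturbations of the Laplacian}, Ann. Acad. Sci. Fenn. Math. Diss., \textbf{139} (2004).
\bibitem{st} M. Salo and L. Tzou, \emph{Carleman estimates and inverse problems for Dirac operators}, Math. Ann., \textbf{344} (2009), 161--184.
\bibitem{sun} Z. Sun, \emph{An inverse boundary value problem for Schr\"odinger operators with vector potentials}, Trans. Amer. Math. Soc., \textbf{338} (1993), 953--969.
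\bibitem{su} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math., \textbf{125} (1987), 153--169.
\end{thebibliography}

\end{document}
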